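\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\newtheorem*{theoremc}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\HH}{\mathbb H}\newcommand{\DD}{\mathbb D}
\newcommand{\FF}{\mathbb F}\newcommand{\Af}{\mathbb A_f}\newcommand{\e}{\mathbf e}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cH}{\mathcal H}\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}\newcommand{\cS}{\mathcal S}
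\newcommand{\bs}{\backslash}\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\Mp}{Mp}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Spin}{Spin}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\CH}{CH}\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\res}{res}\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\den}{den}

\title{Borcherds products and Milnor $K$-theory\\ on orthogonal Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Beilinson's Hodge conjecture in degree two for the complement of any finite union of special divisors in an orthogonal Shimura variety over $\Q$ of dimension at least seven. The required elements of $K_2$ are sums of norms of symbols of Borcherds products. We also show that every class in $\CH^2(X,1)_\Q$ made from special subvarieties is decomposable. Both results rest on a vanishing theorem for the first cohomology of formal Fourier--Jacobi series of genus two.
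\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Much of what is known about algebraic cycles on orthogonal Shimura varieties comes from one supply of rational functions, the products of Borcherds \cite{Bo1}. They give the relations that make the generating series of special divisors modular \cite{Bo2}. Bruinier, Burgos Gil, and K\"uhn \cite{BBK} used them to prove an arithmetic Hirzebruch--Zagier theorem and to compute the arithmetic volume of a Hilbert modular surface. Together with the theory of formal Fourier--Jacobi series, they also give the relations in codimension two \cite{Zh}, \cite{Br3}, \cite{Ra}.

A Borcherds product of weight zero is an element of $K_1$ of the complement of a special divisor. Here we study the next group, $K_2$. For a smooth variety $Y$ defined over $\overline\Q$, a conjecture of Beilinson \cite{Be} predicts that
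\[
\dlog: H^2_{\mathcal M}(Y_\C,\Q(2))\longrightarrow H^2(Y,\Q(2))\cap F^2H^2(Y,\C)
\]
is surjective. In other words, every logarithmic $2$-form with periods in $(2\pi i)^2\Q$ should come from an element of $K_2(\C(Y))_\Q$ without tame symbols on $Y$. The statement in degree one is Abel's theorem. In degree two it is known for hyperplane complements \cite{Bri}, for semiabelian varieties and products of curves \cite{AK}, and for certain generic open surfaces \cite{AS}; see \cite{Ch}, \cite{dJL} for further results. The obstruction lies in the higher Chow group $\CH^2(\cdot,1)$, on which Hodge theory is not known to be faithful.

We prove the conjecture for complements of special divisors in orthogonal Shimura varieties of dimension at least $7$. The closest earlier work is that of Ma \cite{Ma}, who built a complex out of lattices and weakly holomorphic forms and mapped it to the Gersten complex by the Borcherds lift. This produces symbols and higher Chow cycles. Our task is to show that there are enough symbols. One would like to obtain them by a Borcherds lift in genus two, but by the Koecher principle there are no weakly holomorphic Siegel modular forms to lift. Their role is taken by the first coherent cohomology of the open Siegel threefold. A pair of weakly holomorphic elliptic modular forms defines such a class, supported on a Humbert surface. The Hecke translates of that surface correspond to norms of symbols from congruence coverings of the Shimura variety.

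\medskip

The argument is organized as follows.

In Section 1 we define a two-term complex whose kernel is the space of cuspidal symmetric formal Fourier--Jacobi series of weight $k$. We are interested in its cokernel $\cH_k$, and in the subspace $\cK_k$ of classes that vanish on all Humbert surfaces of square discriminant. For $k>3$ we embed $\cH_k$ into the dual of the coherent cohomology just mentioned. For the kernel, the approach through formal completions appears in \cite{BR}, \cite{Fl}, \cite{Fa}.

In Section 2 we bound the dimension of $\cK_k$ at level $N$ by a constant times the index of the level. The proof is an induction on the Jacobi index, in the spirit of Bass and Tate \cite{BT}. At each step a Jacobi form is recovered from its values at torsion points, with the help of a theta quotient of the kind studied in \cite{GSZ}.

In Section 3 we show that, because this bound is uniform in the level, $\cK_k$ generates a vector bundle of finite rank on which $\Sp_4(\Q)$ acts. A Mahler equation at the cusp shows that the bundle is homogeneous. Su's theorem on coherent cohomology \cite{Su} then forces it to vanish.

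In Section 4 we transfer this to orthogonal groups through the Weil representation. For this we extend Bruinier's converse theorem \cite{Br1}, \cite{Br2} to all levels in the dimensions that we need. Section 5 draws the consequences for $K$-theory.

\medskip

Let $V$ be a rational quadratic space of signature $(d,2)$, let $\DD$ be the associated connected hermitian domain, and let $X=\Lambda\bs\DD$ for a neat congruence subgroup $\Lambda$. The special subvarieties of codimension $j$ are the images of the subdomains $\DD_U$ orthogonal to positive definite subspaces $U\subset V$ of dimension $j$. A \emph{Borcherds symbol} is an element $\mathrm N_{X'/X}\{\Psi_1,\Psi_2\}$ of $K_2(\C(X))$, where $X'\to X$ is a congruence covering and the $\Psi_i$ are constant multiples of Borcherds products of weight zero on $X'$.

\begin{theorema}
Let $d\ge7$, and let $Y\subset X$ be the complement of a finite union of special divisors. Then
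\[
\dlog: H^2_{\mathcal M}(Y,\Q(2))\longrightarrow H^2(Y,\Q(2))\cap F^2H^2(Y,\C)
\]
is surjective. Every class is the image of a rational linear combination of Borcherds symbols.
\end{theorema}

This applies for instance to the complements of Noether--Lefschetz divisors in the moduli spaces of polarized K3 surfaces, in any degree and with any neat level structure.

\begin{theoremb}
Let $d\ge 7$. Let $D_i\subset X$ be special divisors, and let $u_i\in\C(D_i)^\times$ have zeros and poles only along special subvarieties, with $\sum_i\dv(u_i)=0$. Then the class of $\sum_i(D_i,u_i)$ in $\CH^2(X,1)_\Q$ lies in the image of $\C^\times\otimes\Pic(X)_\Q$.
\end{theoremb}

Both theorems are deduced from the following result on Siegel modular forms. It resembles the virtual Lefschetz theorems for the singular cohomology of Shimura varieties \cite{Ve}, but here no growth condition is imposed on the classes.

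\begin{theoremc}
Let $k\in\frac12\Z$ with $k>3$. A class in $\cH_k$ whose restrictions to all Humbert surfaces of square discriminant vanish is zero. That is, $\cK_k=0$.
\end{theoremc}

Some bound on $d$ is necessary in Theorem B, since for $d=2$ special curves do carry indecomposable cycles \cite{Mi}. We do not claim that $7$ is optimal. We prove nothing about Beilinson's conjecture in degrees above two, nor about the Hilbert modular surfaces of \cite{BBK} themselves.

\section{Formal Fourier--Jacobi series of genus two}

We put $\e(x)=e^{2\pi ix}$. Points of the Siegel upper half space $\HH_2$ are written $Z=\left(\begin{smallmatrix}\tau_1&z\\ z&\tau_2\end{smallmatrix}\right)$, with $q_i=\e(\tau_i)$ and $\zeta=\e(z)$. Let $G$ and $\Gamma$ be the inverse images of $\Sp_4(\Q)$ and $\Sp_4(\Z)$ in $\Mp_4(\R)$. Weights $k$ lie in $\frac12\Z$. Levels $N$ are multiples of $8$, and the principal congruence subgroup $\Gamma(N)$ is viewed as a normal subgroup of $\Gamma$ through the theta multiplier. A \emph{level group} is a subgroup of a conjugate of $\Gamma(8)$ that contains some $\Gamma(N)$. The corresponding completion of $G$ is $\Mp_4(\Af)$.

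Let $e_1,e_2,f_1,f_2$ be the standard symplectic basis of $\Q^4$. Let $P\subset G$ be the stabilizer of $\langle e_1,e_2\rangle$, let $P_J$ be the stabilizer of $\Q e_2$, and put $B=P\cap P_J$. Then $G=\Gamma B$. For $0\ne v\in\Q^4$, let $|v|>0$ be the rational number such that $v/|v|$ is primitive in $\Z^4$.

\subsection{Cochains}

Let $\FF$ be the ring of formal series $\sum_Ta(T)q_1^n\zeta^rq_2^m$, where $T=[n,r,m]$ runs over positive semidefinite rational binary quadratic forms with bounded denominators. Let $\FF^+$ be the ideal of series supported on $T>0$. We call $m=T(e_2)$ the \emph{index} of a term. The group $P$ acts on $\FF^+$ by the operator $|_k$.

\begin{definition}
A \emph{cochain} of weight $k$ and level $N$ is a map $c:G\to\FF^+$ such that $c(\gamma gb)=c(g)|_kb$ for $\gamma\in\Gamma(N)$ and $b\in B$. Let $\cC_k$ be the space of cochains of all levels. Let $\cS_k$ be the subspace where the same rule holds for all $b\in P$. Let $\cJ_k$ be the subspace where the coefficient of each $q_2^m$ converges and the rule holds, term by term, for all $b\in P_J$. We put
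\[
\cH_k=\cC_k/(\cS_k+\cJ_k).
\]
\end{definition}

The elements of $\cJ_k$ are families of Jacobi cusp forms. The intersection $\cS_k\cap\cJ_k$ consists of symmetric formal Fourier--Jacobi series, and is finite dimensional at each level \cite{Br3}, \cite{Ra}. The group $G$ acts smoothly on all these spaces by left translation. A Siegel modular form $F$ of weight $l$ maps $\cH_k$ to $\cH_{k+l}$ by $c(g)\mapsto(F|_lg)\,c(g)$.

A cochain is determined by its values on $\Gamma$. If $g=\gamma b$, the exponents of $c(g)$ are the forms $T\circ b$, with $T$ an exponent of $c(\gamma)$. In particular:
\begin{equation}\label{content}
\parbox{0.85\textwidth}{if no $c(\gamma)$ with $\gamma\in\Gamma$ has a term of index $<m$, then $c(g)$ has no term of index $<m|ge_2|^2$.}
\end{equation}

\subsection{Restriction to Humbert surfaces}

Let $G_1$ be the inverse image of $\SL_2(\Q)$ in $\Mp_2(\R)$. Cochains of genus one are defined in the same way, as maps from $G_1$ to $q$-series with positive exponents. A cusp form $F$ gives the cochain $h\mapsto F|_kh$. For a weakly holomorphic form $f$ of weight $2-k$ and a cochain $a$, let $r_f(a)$ be the average over $h\in\Mp_2(\Z)$ of the constant term of $(f|h)\,a(h)$. We call $r_f$ a \emph{relation}. By Serre duality, the relations at a given level are exactly the linear forms that involve finitely many coefficients and vanish on cusp forms \cite{Bo2}. A cochain killed by all relations is a cusp form.

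We use two versions of the valence formula. A modular form $F$ of weight $k$ and any level vanishes if
\begin{itemize}
\item[(V1)] the average of $\ord_q(F|h)$ over $h\in\Mp_2(\Z)$ exceeds $k/12$, or
\item[(V2)] $\ord_q(F|h)>pk/12$ for all $h$ in the stabilizer $G_1^{(p)}$ of the lattice $\Z\oplus p\Z$.
\end{itemize}
The first follows by taking the norm to level one, and the second follows from it by rescaling $\tau$.

Map $h=(h_1,h_2)\in G_1\times G_1$ to $G$ by letting $h_i$ act on $\langle e_i,f_i\rangle$. Let $w\in P\cap\Gamma$ interchange the subscripts $1$ and $2$. For $c\in\cC_k$ and $g\in G$ put
\begin{equation}\label{res}
\res_g(c)(h)=\big(c(gh)-c(ghw)|_kw^{-1}\big)\big|_{z=0}.
\end{equation}
This is a cochain of genus one in each variable.

\begin{definition}
Let $\cK_k\subset\cH_k$ consist of the classes $c$ such that $(r_1\otimes r_2)(\res_gc)=0$ for all $g\in G$ and all relations $r_1,r_2$.
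\end{definition}

This is well defined. The expression \eqref{res} vanishes on $\cS_k$, and on $\cJ_k$ its first term is killed by $r_1$ and its second by $r_2$. The space $\bigoplus_k\cK_k$ is stable under $G$ and under multiplication by Siegel modular forms.

\subsection{Duality with coherent cohomology}

Let $\cA_N=\Gamma(N)\bs\HH_2$. Let $\bar\cA_N$ be Igusa's compactification \cite{Ig}, with boundary $D$ and line bundle of modular forms $\omega$. Its canonical bundle is $\Omega^3=\omega^3(-D)$. The image $H_N$ of $\{z=0\}$ is a product $Y(N)\times Y(N)$ of affine modular curves. Its closure is $X(N)\times X(N)$ and meets $D$ transversally.

The zero locus of Igusa's cusp form $\chi_{10}$ in $\cA_N$ is the disjoint union of the $\Gamma$-translates of $H_N$, and the cusp form $\chi_{12}$ has no zero on it. So $\cA_N$ is covered by the two affine sets $\chi_{10}\ne0$ and $\chi_{12}\ne0$. Consequently $H^1(\cA_N,\cdot)$ is right exact on coherent sheaves. Moreover, for a vector bundle this group is spanned by the classes of polar parts along the translates of $H_N$.

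\begin{proposition}\label{dual}
For each level group $\Gamma'$ there is a pairing $\langle c,y\rangle$ between $\cH_k^{\Gamma'}$ and $H^1(\Gamma'\bs\HH_2,\omega^{-k}\otimes\Omega^3)$ with the following properties.

i) It is invariant under $G$ and compatible with multiplication by modular forms. Raising the level of $c$ is adjoint to taking the trace of $y$.

ii) Let $y$ be the class of the polar part $f(\tau_1)f'(\tau_2)z^{-1}d\tau_1\,dz\,d\tau_2$ along $H_N$, where $f,f'$ are weakly holomorphic of weight $2-k$. Then $\langle c,y\rangle$ is a multiple of $(r_f\otimes r_{f'})(\res_1c)$.

iii) If $k>3$ and $\langle c,y\rangle=0$ for all $y$, then $c=0$.
\end{proposition}

\begin{proof}
It suffices to construct the pairing for $\Gamma(N)$; the other levels are obtained by averaging. Put $\cL=\omega^k(-D)$, and let $D_j$ be the scheme $jD$. Let $D_j^\circ$ be its part above the open one-dimensional cusps. Let $\hat D_j$ and $\hat D_j^\circ$ be the base changes to the completed local rings of the Satake compactification at the zero-dimensional cusps. Formal gluing gives an exact sequence
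\[
0\to H^0(D_j,\cL)\to H^0(D_j^\circ,\cL)\oplus H^0(\hat D_j,\cL)\to H^0(\hat D_j^\circ,\cL)\to H^1(D_j,\cL).
\]
Along $D^\circ$ the variety is formally a line bundle over an elliptic scheme. So sections on $D_j^\circ$ are Fourier--Jacobi polynomials with indices in $(0,j/N]$ whose coefficients are weakly holomorphic Jacobi forms. Sections on $\hat D_j^\circ$ are such polynomials, one for each element of $\Gamma(N)\bs G/B$, whose coefficients are combinations of theta series over the ring of formal Laurent series in $q_1^{1/N}$. By the theorem on formal functions, $\varprojlim_jH^0(\hat D_j,\cL)$ is the product of the completed stalks of the sheaf of cusp forms. This is $\cS_k^{\Gamma(N)}$, see \cite[Chapter V.2]{FC}.

A cochain $c$ therefore defines classes $[c]_j\in H^1(D_j,\cL)$, which vanish on $\cS_k+\cJ_k$. Any $y$ comes from $H^1(\bar\cA_N,\Omega^3\otimes\cL^{-1}(jD))$ for large $j$. We pair it by Serre duality with the image of $[c]_j$ in $H^2(\bar\cA_N,\cL(-jD))$. By the transitivity of trace maps,
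\[
\langle c,y\rangle=\sum_{g\in\Gamma(N)\bs G/B}\Res_{q_1}\tr\,\Res_{q_2}\big(c(g)\,y\big).
\]
Here one takes the residue along a component of $D^\circ$, then the trace on $H^1$ of its elliptic fibers, and then the residue at a cusp of the base curve. These operations are compatible with finite maps. They refer only to the partial compactification along one-dimensional cusps, which is functorial for $G$. This proves (i).

For the class in (ii), the trace is the residue at $z=0$ along the sections that the closure of $H_N$ cuts out on $D^\circ$. Each pair of cusps $h=(h_1,h_2)$ contributes twice, through $g=h$ and $g=hw$. The signs are opposite, since $w$ reverses $d\tau_1\wedge d\tau_2$. This gives (ii).

If $k>3$, then $H^1(\bar\cA_N,\cL)=0$ by the Kawamata--Viehweg theorem. The hypothesis of (iii) thus gives $[c]_j=0$ for all $j$. The resulting decompositions of the truncations of $c$ form an inverse system of nonempty finite dimensional affine spaces, so they can be chosen compatibly. Hence there is $s\in\cS_k$ such that $c-s$ is a series of weakly holomorphic Jacobi forms. It is supported on $T>0$, so it lies in $\cJ_k$.
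\end{proof}

\section{Jacobi forms and torsion points}

The aim of this section is Theorem \ref{dim}. We assume $k>0$. Until that theorem, $c$ is a cochain of level $N$ whose class lies in $\cK_k$, and $m$ is a rational number that is large in terms of $k$ alone. We assume that no $c(\gamma)$, $\gamma\in\Gamma$, has a term of index $<m$. We write $\phi_\gamma(\tau,z)$ for the coefficient of $q_2^m$ in $c(\gamma)$, with $\tau=\tau_1$ and $q=q_1$.

For $v=(x,y)\in\Q^2$ let $u_v\in B$ be the unipotent element
\[
e_1\mapsto e_1+xe_2,\qquad e_2\mapsto e_2,\qquad f_1\mapsto f_1+ye_2,\qquad f_2\mapsto f_2+ye_1-xf_1 .
\]
For a series $\phi=\sum a(n,r)q^n\zeta^r$ of index $m$ put
\[
\phi[v]=\e\big(m(x^2\tau+xy)\big)\phi(\tau,x\tau+y),\qquad
\ord(\phi,x)=\min_{a(n,r)\ne0}(n+rx+mx^2).
\]
The restriction of $(\phi q_2^m)|u_v$ to $z=0$ is $\phi[v]q_2^m$. We denote the denominator of $x$ by $\den(x)$.

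\subsection{Modularity at torsion points}

\begin{lemma}\label{torsion}
Let $p\le m^{3/4}$ be a prime, $v=(x,y)\in\frac1p\Z^2$, and $\gamma\in\Gamma$. There is a cusp form $F_{\gamma,v}$ of weight $k$ with
\[
F_{\gamma,v}=\phi_\gamma[v]+O\big(q^{m/\den(x)^2}\big).
\]
The family $(F_{\gamma,v})$ obeys the same transformation laws under $P_J\cap\Gamma$ as the specializations $\Phi_\gamma[v]$ of the index $m$ part of an element of $\cJ_k^{\Gamma(N)}$.
\end{lemma}

\begin{proof}
Put $g=\gamma u_v$. Let $a(h_1)$ be the coefficient of $q_2^m$ in $c(g(h_1,1))|_{z=0}$. Let $r_1$ be any relation that involves at each $h_1$ only exponents below $t(h_1)=m|g(h_1,1)e_1|^2$. By \eqref{content}, $r_1$ kills the second term of \eqref{res}.

Applying $r_1$ to $\res_g(c)$ gives a cochain in the second variable. It is killed by all relations, so it is a cusp form. For $h_2\in G_1^{(p)}$ the vector $g(h_1,h_2)e_2$ is integral. By \eqref{content} the cusp form has order at least $m$ at all these $h_2$, so it vanishes by (V2). In particular $r_1(a)=0$.

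By linear algebra there is a cusp form $F$ with $F|h_1=a(h_1)+O(q^{t(h_1)})$ for all $h_1$. For $h_1\in\Mp_2(\Z)$ we have $u_v(h_1,1)=(h_1,1)u_{v'}$, where $v'=(x',y')$ runs through the $\SL_2(\Z)$-orbit of $v$. Then $t(h_1)=m/\den(x')^2$. A proportion at least $1/(p+1)$ of the $h_1$ have $x'\in\Z$, so $F$ is unique by (V1). We put $F_{\gamma,v}=F$.

By uniqueness $F$ depends only on $\Gamma(N)g$. It is replaced by $F|h_1$ when $g$ is replaced by $g(h_1,1)$, and it is multiplied by $\e(mb)$ when $g$ is composed with $\tau_2\mapsto\tau_2+b$. These are the asserted laws.
\end{proof}

\subsection{Interpolation}

\begin{lemma}\label{interp}
There is an element $(\Phi_\gamma q_2^m)$ of $\cJ_k^{\Gamma(N)}$ such that $\ord(\phi_\gamma-\Phi_\gamma,x)>k$ for all $\gamma\in\Gamma$ and $x\in\R$.
\end{lemma}

\begin{proof}
Choose distinct primes $p_1,\dots,p_K$ between $m^{2/5}$ and $1.1\,m^{2/5}$, with $K$ minimal such that
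\[
2\mu:=1+\sum_{i=1}^K(p_i^2-1)>2m .
\]
Then $K\le2m^{1/5}+O(1)$, so enough primes exist. With $M=m/\max p_i^2\ge0.82\,m^{1/5}$ we have
\begin{equation}\label{slack}
M-K/4>k .
\end{equation}
Let $\Sigma=\bigcup_i\frac1{p_i}\Z^2$, which has $2\mu$ points modulo $\Z^2$. Let $\vartheta$ be the odd Jacobi theta function, and put
\[
\Theta(\tau,z)=\vartheta(\tau,z)\prod_{i=1}^K\frac{\vartheta(\tau,p_iz)}{\vartheta(\tau,z)} .
\]
This has weight $1/2$, index $\mu$, and a character of finite order. Its zeros are simple and lie exactly at the points $x\tau+y$ with $(x,y)\in\Sigma$. Each $\ord(\vartheta(\tau,pz),x)$ lies in $[0,1/8]$, so
\[
|\ord(\Theta,x)|\le K/8 .
\]
By the product expansion of $\vartheta$, the terms of $\Theta$ of minimal order at $x$ form a Laurent polynomial in $\zeta$ whose nonzero roots are simple and are the $\e(y)$ with $(x,y)\in\Sigma$. So for $v\in\Sigma$ the series $(\partial_z\Theta)[v]$ has order $\ord(\Theta,x)$.

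\emph{Construction of $\Phi$.} Fix $\tau$. The families of functions of $z$, indexed by $\gamma\in\Gamma(N)\bs\Gamma$, that obey the same elliptic transformation law as $(\phi_\gamma)$ are the sections of a vector bundle on $\C/(\Z\tau+\Z)$. The values $F_{\gamma,v}(\tau)$ define a section of this bundle over $\Sigma$. By Serre duality it extends to a global section if and only if all the residue sums
\[
R(\Xi)=\sum_\gamma\sum_{v\in\Sigma/\Z^2}\frac{F_{\gamma,v}\,\Xi_\gamma[v]}{(\partial_z\Theta)[v]}
\]
vanish. Here $(\Xi_\gamma/\Theta)$ runs through the sections of the dual bundle with simple poles on $\Sigma$.

The $\Xi_\gamma$ are theta functions of index $m'=\mu-m>0$. So we may let $\Xi$ run through a fixed finite dimensional space of families
\[
\Xi_\gamma=\sum_ra_\gamma(r)q^{r^2/4m'}\zeta^r
\]
with $a_\gamma$ periodic. The group $\Mp_2(\Z)$ acts on this space in weight $1/2$ through a finite quotient. Hence the $R(\Xi)$ form an $\Mp_2(\Z)$-stable space of modular forms of weight $k-1$.

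The family $(\phi_\gamma)$ is a combination of theta series with formal coefficients in $q$. By the residue theorem, the sum $R(\Xi)$ therefore vanishes if each $F_{\gamma,v}$ is replaced by $\phi_\gamma[v]$. Since $\Xi_\gamma[v]$ has nonnegative order, Lemma \ref{torsion} gives $\ord_qR(\Xi)\ge M-K/8$. So $R(\Xi)=0$ by \eqref{slack} and (V1).

We obtain a family $\Phi$ with $\Phi_\gamma[v]=F_{\gamma,v}$ for $v\in\Sigma$. It is unique because $\mu>m$, and so it satisfies the modular transformation law. By Cramer's rule its theta coefficients are holomorphic in $\tau$ and meromorphic at the cusp.

\emph{The order of $\psi=\phi-\Phi$.} We may assume $\psi\ne0$. We know that $\psi_\gamma[v]=O(q^M)$ for $v\in\Sigma$. The function
\[
\delta(x)=\min_\gamma\ord(\psi_\gamma,x)-\ord(\Theta,x)
\]
is continuous and periodic, so it has a minimum at some $x_0$. Let $\psi'$ be a part of some $\psi_\gamma$, with $r$ in a single class modulo $\Z$, that attains the minimal order at $x_0$. Varying $y$ modulo $\Z$ shows that also $\psi'[v]=O(q^M)$ for $v\in\Sigma$.

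Let $r_-\le r_+$ be the extreme exponents of $\zeta$ among the terms of $\psi'$ of minimal order at $x_0$. Define $s_-\le s_+$ likewise for $\Theta$. For small $t>0$ we have
\[
0\le\delta(x_0+t)-\delta(x_0)\le(r_--s_--2m'x_0)t-m't^2 ,
\]
so $r_--s_->2m'x_0$. In the same way $r_+-s_+<2m'x_0$. Thus $r_+-r_-<s_+-s_-$. The leading polynomial of $\psi'$ at $x_0$ therefore cannot vanish at all $s_+-s_-$ roots of the leading polynomial of $\Theta$. So there is $v=(x_0,y)\in\Sigma$ with $\ord(\psi',x_0)=\ord_q\psi'[v]\ge M$.

It follows that $\delta\ge M-K/8$, and $\ord(\psi_\gamma,x)\ge M-K/4>k$ for all $x$. In particular $\Phi$ is supported on $T>0$.
\end{proof}

\subsection{A bound that is uniform in the level}

\begin{proposition}\label{step}
There is $c'\in\cS_k^{\Gamma(N)}+\cJ_k^{\Gamma(N)}$, with both summands free of terms of index $<m$ on $\Gamma$, such that $c-c'$ has no terms of index $\le m$ on $\Gamma$.
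\end{proposition}

\begin{proof}
By Lemma \ref{interp} we may assume that $\ord(\phi_\gamma,x)>k$ for all $\gamma$ and $x$. We first show that the $\phi_\gamma$ have no terms with $n<m$.

For primes $p<\sqrt{m/k}$, the forms of Lemma \ref{torsion} have order $>k$ at every cusp, so they vanish. Hence $\phi_\gamma(\tau,y)=O(q^m)$ for $y\in\frac1p\Z$. This gives $\gg m/\log m$ values of $y$ modulo $\Z$. In the coefficient of $q^n$, the exponents $r$ in a given class modulo $\Z$ satisfy $r^2<4nm$, so they form at most $4\sqrt{nm}+1$ consecutive terms. The coefficient therefore vanishes for $n<m/\log^3m$.

Now let $p\le m^{3/4}$ be any prime. The forms $F_{\gamma,v}$ have order at least $m/\log^3m$ at a proportion $1/(p+1)$ of the cusps, so they vanish by (V1). This gives $\gg m^{3/2}/\log m$ values of $y$, more than $4m+1$. So all terms with $n<m$ vanish.

By elliptic invariance, each remaining exponent $T$ of index $m$ satisfies $T(e_1+je_2)\ge m$ for all $j\in\Z$. Hence $n-r^2/4m\ge3m/4$, and
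\begin{equation}\label{minimal}
T(ae_1+be_2)\ge3m\qquad\text{for }|a|\ge2 .
\end{equation}
So $T$ has minimum $m$ on $\Z^2\setminus\{0\}$. The vector $e_2$ is minimal, and any minimal vector not parallel to $e_2$ forms a basis with it.

We claim that $c(\gamma)$ and $c(\gamma w)|w^{-1}$ have the same coefficient at each $[m,r,m]$. Let $p\le m^{3/4}$ be prime, $y\in\frac1p\Z$, and $g=\gamma u_{(0,y)}$. For $h\in G_1^{(p)}\times G_1^{(p)}$ the vectors $ghe_1$ and $ghe_2$ are integral. So the only term of $\res_g(c)(h)$ with both exponents at most $m$ is the term $q_1^mq_2^m$. By (V2), the $m$-th coefficient of a cusp form is a linear combination of its coefficients of exponent $<m$ at elements of $G_1^{(p)}$. We apply this relation in both variables, and find that the coefficient of $q_1^mq_2^m$ in $\res_g(c)(1)$ vanishes. There are more than $4m+1$ values of $y$ modulo $\Z$, so the claim follows.

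For $T$ with minimum $m$, choose $b\in P\cap\Gamma$ such that $be_2$ is a minimal vector of $T$. Let $s(\gamma)$ have the same coefficient at $T$ as $c(\gamma b)|b^{-1}$, and let it have no terms with any other minimum. By the claim this does not depend on $b$, and it defines $s\in\cS_k^{\Gamma(N)}$. The cochain $c-s$ has no terms of index $\le m$.
\end{proof}

\begin{theorem}\label{dim}
There is a constant $C_k$ such that $\dim\cK_k^{\Gamma(N)}\le C_k[\Gamma:\Gamma(N)]$ for all $N$.
\end{theorem}

\begin{proof}
Let $m_0=m_0(k)$ be such that Proposition \ref{step} holds for $m>m_0$. Suppose that a cochain with class in $\cK_k$ has no terms of index $\le m_0$ on $\Gamma$. Applying the proposition to the successive indices in $\frac1N\Z$ and summing the corrections shows that it lies in $\cS_k+\cJ_k$.

Call a cochain normalized if the coefficient of $c(\gamma)$ at $T$ vanishes whenever $\gamma\in\Gamma$ and $\pm e_2$ are the only minimal vectors of $T$. The recipe for $s$ in the last proof shows that every class has a normalized representative. By \eqref{minimal} and elliptic invariance, the terms of index $\le m_0$ of a normalized cochain are determined by its terms with $n\le m\le m_0$. There are $O(N^3)$ such exponents at level $N$. By the invariance under integral translations, only $O([\Gamma:\Gamma(N)]/N^3)$ of the series $c(\gamma)$ need to be given.
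\end{proof}

\section{Equivariant vector bundles on Siegel threefolds}

An \emph{equivariant bundle} is a holomorphic vector bundle $\cF$ on $\HH_2$ with an action of $\Sp_4(\Q)$, together with compatible algebraic structures on its quotients by the level groups, such that the action is algebraic. An \emph{invariant form} on $\cF$ is a $G$-invariant family $\eps$ of linear forms on the spaces $H^1(\Gamma'\bs\HH_2,\cF)$ that is compatible with traces. We say that $\eps$ \emph{kills simple poles} if it vanishes on the classes of all polar parts of order one along the $H_N$.

\subsection{The bundle generated by $\cK_k$}

\begin{lemma}\label{fiber}
There is a weight $l$ such that, for every $N$, the space $M_l(N)$ of modular forms of weight $l$ for $\Gamma(N)$ takes arbitrary values on each fiber of $\cA_N\to\cA_8$.
\end{lemma}

\begin{proof}
Let $\pi$ be the map from $\bar\cA_N$ to the Satake compactification of $\cA_8$, and let $\omega^a$ be very ample there. By Grauert--Riemenschneider and Kawamata--Viehweg vanishing, $\pi_*\Omega^3\otimes\omega^{4a}$ is $0$-regular in the sense of Mumford. It is therefore globally generated, and we take $l=4a+3$.
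\end{proof}

\begin{proposition}\label{bundle}
Let $k>3$ and suppose that $\cK_k\ne0$. Then there are an equivariant bundle $\cE\ne0$ and an invariant form $\eps$ on $\cE\otimes\Omega^3$ that kills simple poles, such that $\eps$ is nonzero on $H^1(\cE'\otimes\Omega^3)$ for every nonzero coherent subsheaf $\cE'\subset\cE$.
\end{proposition}

\begin{proof}
On $\cA_N$ consider the sheaf $\mathcal P_N=\cK_k^{\Gamma(N)}\otimes\omega^{-k}$. Proposition \ref{dual} gives a linear form $\eps$ on $H^1(\mathcal P_N\otimes\Omega^3)$. Call a coherent subsheaf $\mathcal N$ \emph{null} if $\eps$ vanishes on $H^1(\mathcal N\otimes\Omega^3)$. Since $H^1$ is right exact, a sum of null subsheaves is null. Let $\cE_N$ be the quotient of $\mathcal P_N$ by the largest one. Again by right exactness, $\eps$ descends to $\cE_N$, and $\cE_N$ has no nonzero null subsheaf. By Proposition \ref{dual} (iii) we have $\cE_N\ne0$ for suitable $N$.

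After pull-back to a higher level, the largest null subsheaf is stable under the Galois group, so it descends. Thus the pull-back of $\cE_N$ is a subsheaf of $\cE_{N'}$ when $N\mid N'$. We show that this increasing system stabilizes.

Let $N\mid N'\mid N''$ and work on $\cA_{N''}$. Put
\[
W_N=M_l(N'')\cdot\cK_k^{\Gamma(N)}\subset\cK_{k+l}^{\Gamma(N'')}.
\]
A sum $\sum F_i\otimes c_i$ defines a map $\omega^{-k-l}\to\cE_{N'}$, which pulls $\eps$ back to $\langle\sum F_ic_i,\cdot\rangle$. If $\sum F_ic_i=0$, the image of the map is null, so the map is zero. We obtain a linear map
\[
W_{N'}/W_N\longrightarrow H^0\big(\cA_{N''},(\cE_{N'}/\cE_N)\otimes\omega^{k+l}\big).
\]
If $\cE_{N'}\ne\cE_N$, the support of the quotient is stable under $\Gamma$, so it contains a whole fiber over $\cA_8$. Lemma \ref{fiber} then gives $\dim W_{N'}/W_N\ge[\Gamma(8):\Gamma(N'')]$. By Theorem \ref{dim} in weight $k+l$, a strictly increasing chain of the $\cE_N$ has length at most $C_{k+l}[\Gamma:\Gamma(8)]$.

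The union $\cE$ is therefore coherent, and $G$ acts on it. The kernel of $G\to\Sp_4(\Q)$ acts by the same sign on $\cK_k$ and on $\omega^k$, hence trivially on $\cE$. The locus where $\cE$ is not locally free is a proper closed subset of $\HH_2$ that is stable under $\Sp_4(\Q)$, so it is empty. Since $H_N$ is affine, polar parts lift from $\cE$ to $\mathcal P_N$. So $\eps$ kills simple poles by Proposition \ref{dual} (ii).
\end{proof}

\subsection{Homogeneity}

For integers $k_1\ge k_2$, let $\cF_{k_1,k_2}$ be the automorphic bundle attached to $\Sym^{k_1-k_2}\otimes\det^{k_2}$.

\begin{proposition}\label{homog}
Every nonzero equivariant bundle $\cE$ contains some $\cF_{k_1,k_2}$ as an equivariant algebraic subbundle.
\end{proposition}

\begin{proof}
We first construct a frame of $\cE^\vee$ that is invariant under the group $\mathcal T=\Sym_2(\Q)$ of translations.

\emph{A formal frame.} Let $\nu$ be the rank of $\cE$. Choose algebraic sections $s_1,\dots,s_\nu$ of $\cE\otimes\omega^a$ and $s'_1,\dots,s'_\nu$ of $\cE^\vee\otimes\omega^a$, of some level $N$, with $\Delta=\det(s_i,s'_j)\neq0$. Let $\Pi$ and $\Pi'$ be the spans of their $\mathcal T$-translates. By the Koecher principle, $(s,s')$ is a modular form for $s\in\Pi$ and $s'\in\Pi'$. Its exponents lie in a fixed lattice, since $\mathcal T$ is abelian and $N\Sym_2(\Z)$ acts trivially.

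Let $\mathbb L$ be the fraction field of $\FF$. We identify a section $s'$ with the vector $((s_i,s'))_i\in\mathbb L^\nu$. The action of $P$ extends to a semilinear action on $\mathbb L^\nu$. Measure the order of a series by the trace of its exponents, and put $o(s')=\min_{s\in\Pi}\ord(s,s')$. This is invariant under $\mathcal T$. By Cramer's rule it differs from the order of the vector $s'$ by at most $\ord\Delta$. So the quotients $\Pi'/\{o>M\}$ are finite dimensional representations of the torsion abelian group $\mathcal T/N\Sym_2(\Z)$. Each $s'_j$ is therefore a formally convergent sum of $\mathcal T$-eigenvectors in $\FF^\nu$. Since $\Delta\ne0$, some of these eigenvectors form a basis of $\mathbb L^\nu$.

The eigenvectors of $\mathcal T$ in $\mathbb L$ are multiples of monomials, as one sees by expanding along a generic ordering of the exponents. So the characters of the eigenvectors in $\mathbb L^\nu$ form finitely many classes modulo the characters of monomials. These classes lie in a $\Q$-vector space. The element $Z\mapsto4Z$ of $P$ permutes them by multiplication by $4$, so they are trivial. After multiplying by monomials, we obtain an invertible matrix $Y$ whose columns form a basis over $\C$ of the $\mathcal T$-invariants in $\mathbb L^\nu$. The same element of $P$ preserves the invariants, so
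\begin{equation}\label{mahler}
Y(Z)=J(Z)\,Y(4Z)\,A ,
\end{equation}
where $A$ is constant and the entries of $J$ are quotients of modular forms.

\emph{Convergence.} Choose a small rational simplicial cone around a positive definite matrix with $\Q$-linearly independent entries. Let $t=(t_1,t_2,t_3)$ be the corresponding monomial coordinates, for a sufficiently divisible lattice. If the cone is small enough, each of the finitely many nonzero series in question, including $\Delta$ and $\det Y$, is a monomial times a unit of $\C[[t]]$. After extracting a monomial from $Y$, equation \eqref{mahler} reads
\[
Y_1(t)=t^{-\alpha}J_1(t)\,Y_1(t_1^4,t_2^4,t_3^4)\,A,
\]
where $Y_1$ is a formal power series and $J_1$ is a convergent one.

Let $y_n$ be the sum of the norms of the coefficients of $Y_1$ of total degree $n$. For some $C$ and $R\ge2$ we have
\[
y_n\le C\sum_{4i\le n+|\alpha|}R^{\,n+|\alpha|-4i}y_i .
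\]
By induction $y_n=O(R^{4n})$. Thus $Y$ converges and defines a $\mathcal T$-invariant holomorphic frame of $\cE^\vee$ on a tube $\Sym_2(\R)+iO$, where $O$ is nonempty, open, and convex.

\emph{Extension of the action.} The $\GL_2(\Q)$-translates of this tube cover $\HH_2$. Two invariant frames over a connected tube differ by a constant matrix. As $\HH_2$ is simply connected, $\cE$ has a global $\mathcal T$-invariant frame. So the action of the rational upper translations extends real analytically to all real ones. By conjugation the same holds for the lower translations.

On a dense Zariski open subset of $\Sp_4$, an element is a product of upper and lower translations whose parameters are rational functions over $\Q$. Indeed, three translations give $\left(\begin{smallmatrix}0&S\\-S^{-1}&0\end{smallmatrix}\right)$ for any invertible symmetric $S$, a generic matrix in $\GL_2$ is the product of a diagonal and a symmetric matrix, and one concludes with the Bruhat decomposition. By density, the action of $\Sp_4(\Q)$ on $\cE$ extends to a real analytic action of $\Sp_4(\R)$ by holomorphic bundle maps.

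So $\cE$ is a homogeneous holomorphic bundle. It is attached to a finite dimensional module for $\mathrm U(2)$ and the antiholomorphic part $\mathfrak p^-$ of the Lie algebra. An irreducible $\mathrm U(2)$-submodule killed by $\mathfrak p^-$ gives an equivariant holomorphic embedding $\cF_{k_1,k_2}\to\cE$. Its pairings with algebraic sections of $\cE^\vee\otimes\omega^a$ are vector valued modular forms, so the embedding is algebraic by the Koecher principle.
\end{proof}

\subsection{Invariant forms}

Let $M_a^!$ be the space of weakly holomorphic elliptic modular forms of weight $a\in\Z$ and arbitrary congruence level.

\begin{lemma}\label{genusone}
Let $\lambda\ne0$ be an $\SL_2(\Q)$-invariant linear form on $M_a^!$. Then $a=0$ and $\lambda(1)\ne0$.
\end{lemma}

\begin{proof}
Let $T_p$ be the averaging operator of the double coset of $\mathrm{diag}(p,p^{-1})$, so that $\lambda T_p=\lambda$. The operator $T_p-1$ is invertible on cusp forms of level prime to $p$. It is also invertible on the Eisenstein series $E_a$ for $a\ge4$. Since $\lambda$ factors through the trace to level one, it vanishes on all holomorphic forms if $a\ne0$, and also if $a=0$ and $\lambda(1)=0$.

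In these cases $\lambda(f)=r_f(b)$ for a cochain $b$ of weight $2-a$ and level one. By invariance, $gb-b$ is a cusp form for every $g\in\SL_2(\Q)$. Change $b$ by a cusp form so that $T_2b=b$. Then $(T_p-1)b$ is a cusp form killed by $T_2-1$, so $T_pb=b$ for all $p$. Next, $gb-b$ is killed by $T_p-1$ for large $p$, so $gb=b$. A series with positive exponents that is invariant under all rational translations is zero. Hence $\lambda=0$, a contradiction.
\end{proof}

\begin{proposition}\label{invariant}
An invariant form $\eps$ on $\cF=\cF_{k_1,k_2}$ that kills simple poles is zero.
\end{proposition}

\begin{proof}
Suppose that $\eps\ne0$. Let $j$ be the least order of a polar part along some $H_N$ on which $\eps$ does not vanish. Then $j\ge2$. The leading coefficients of polar parts of order $j$, at all levels, form the space
\[
\bigoplus_{i=0}^{k_1-k_2}M^!_{k_1-i-j}\otimes M^!_{k_2+i-j}.
\]
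After division by the volume of $H_N$, the form $\eps$ induces a nonzero linear form on this space. It is invariant under $\SL_2(\Q)^2$ and under $w$. By Lemma \ref{genusone} we have $k_1+k_2=2j$, and $\eps$ is nonzero on every polar part with leading term $\sigma_0z^{-j}$, where $\sigma_0$ is the vector of weight $(j,j)$. The element $w$ fixes $z$ and multiplies $\sigma_0$ by $(-1)^{k_2}$. Hence
\begin{equation}\label{weights}
k_1+k_2\ge4\qquad\text{and}\qquad k_2\ \text{is even}.
\end{equation}

We next construct such a polar part that is regular at the boundary. Put $\tau=\mathrm{diag}(\tau_1,\tau_2)$ and $E=\frac{\pi i}{6}\mathrm{diag}(E_2(\tau_1),E_2(\tau_2))$, and let
\[
p(\tau)=\begin{pmatrix}1&\tau\\0&1\end{pmatrix}\begin{pmatrix}1&0\\E&1\end{pmatrix}\in\Sp_4(\C).
\]
The transformation law of $E_2$ says that $p(\gamma\tau)^{-1}\gamma\,p(\tau)$ is diagonal for $\gamma\in\SL_2(\Z)^2$. The points $p(\tau)\cdot\left(\begin{smallmatrix}0&\xi\\\xi&0\end{smallmatrix}\right)$ give coordinates $(\tau_1,\tau_2,\xi)$ near $\{z=0\}$, with $z=\xi+O(\xi^3)$. Let $\sigma$ be the section of $\cF$ obtained by transporting $\sigma_0\xi^{-j}$ by $p(\tau)$.

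Since $\sigma_0\xi^{-j}$ is fixed by the diagonal torus, $\sigma$ is invariant under $\SL_2(\Z)^2$. Its Laurent coefficients in $z$ are polynomials in $E_2$ and its derivatives, so they are regular at the cusps. Thus $\sigma$ is a polar part of the canonical extension $\cF^{\rm can}$ along the closure of $H_N$. It follows that $\eps$ is nonzero on $H^1(\bar\cA_N,\cF^{\rm can})$. On this linear form each Hecke operator of $\Sp_4$ at a prime $p\nmid N$ acts by its degree.

By the main theorem of \cite{Su}, the cohomology of $\cF^{\rm can}$ is isomorphic, as a Hecke module, to the relative Lie algebra cohomology of the space of automorphic forms with respect to the parabolic subalgebra $\mathfrak k\oplus\mathfrak p^-$, with coefficients in the representation defining $\cF$. By the Casselman--Osborne theorem only the infinitesimal character $(k_1-1,k_2-2)$ contributes. So there is an automorphic form with this infinitesimal character and with the Satake parameters $(p^2,p,1,p^{-1},p^{-2})$ of the trivial representation at almost all $p$.

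This form is not cuspidal, by strong approximation. Its cuspidal support is not on a maximal parabolic subgroup either, because the quotient of the two Satake parameters of a cusp form on $\GL_2$ has absolute value less than $p$. So the support consists of Hecke characters of the torus. Their exponents are determined by the Satake parameters, and are conjugate to $(2,1)$ under the Weyl group. Hence $(k_1,k_2)$ is one of
\[
(0,0),\quad(2,0),\quad(3,1),\quad(3,3).
\]
None of these satisfies \eqref{weights}.
\end{proof}

\begin{proof}[Proof of Theorem C]
Suppose that $\cK_k\ne0$, and take $\cE$ and $\eps$ as in Proposition \ref{bundle}. By Proposition \ref{homog}, $\cE\otimes\Omega^3$ contains some $\cF_{k_1,k_2}$. The restriction of $\eps$ to it is nonzero and kills simple poles. This contradicts Proposition \ref{invariant}.
\end{proof}

\section{Borcherds products and their symbols}

Let $(V,Q)$ have signature $(d,2)$ with $d\ge6$, and put $k=d/2+1$. We write $S(V^j)$ for the space of Schwartz--Bruhat functions on $V(\Af)^j$. It carries the Weil representation $\rho$ of $G_1$ for $j=1$, and of $G$ for $j=2$. We normalize $\rho$ so that $b\in P$ acts termwise in weight $k$ on the formal series $\sum_x\varphi(x)\e(\tr Q(x)Z)$ by $\varphi\mapsto\rho(b)^{-1}\varphi$, and likewise in genus one.

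In this section $\Lambda$ is a neat congruence subgroup that is the image of a congruence subgroup of $\Spin(V)$. Such groups are cofinal. Let $\bar\Lambda$ be the adelic closure. For a positive definite rational matrix $T$ of size $j\le2$, Witt's theorem and strong approximation give a bijection
\begin{equation}\label{orbits}
\Lambda\bs\{x\in V^j:Q(x)=T\}\;\cong\;\bar\Lambda\bs\{x\in V(\Af)^j:Q(x)=T\},
\end{equation}
and the orbits on the right are open in the quadric.

\subsection{Two lemmas on the Weil representation}

Let $W\ne0$ be a symplectic space over $\Q_p$. Adding a hyperbolic plane to $V_p$ tensors the Weil representation of $\Mp(W)$ with the linear representation $S(W)$. The torus of that plane acts on $S(W)$ by dilations, up to scalars. The exchange of its two isotropic lines acts by the symplectic Fourier transform $\mathfrak F$.

\begin{lemma}\label{split}
There is a linear combination $u$ of the identity and the dilation by $p^2$ such that $u$ and $\mathfrak F(1-u)$ both map $S(W)$ into $S(W\setminus0)$. In particular the $\Sp(W)$-module $S(W)$ is a direct summand of $S(W\setminus0)^{\oplus2}$.
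\end{lemma}

\begin{proof}
The dilation preserves $\varphi(0)$ and multiplies $\int\varphi$ by a constant different from $1$. So we can choose $u$ with $(u\varphi)(0)=0$ and $\int u\varphi=\int\varphi$.
\end{proof}

The next lemma is a flatness statement of the kind expected in the stable range; compare \cite{APS}. Homology is taken in the category of smooth representations.

\begin{lemma}\label{flat}
Let $d\ge7$, and let $A$ be an admissible representation of $\Mp_4(\Af)$. Then every smooth extension of $S(V^2)^\Lambda$ by $A$ splits.
\end{lemma}

\begin{proof}
The obstruction is a linear form on $H_1(\Mp_4(\Af),S(V^2)^\Lambda\otimes A^\vee)$, and $S(V^2)^\Lambda$ is a direct summand of $S(V^2)$. Each $V_p$ has Witt index at least $3$. Treating one prime after another and passing to the limit, we see that it suffices to prove
\[
H_1\big(\Sp(W),S(W)^{\otimes3}\otimes M_0\big)=0
\]
for $\dim W=4$ and every smooth module $M_0$. Let $J$ be the stabilizer of a vector $v\ne0$, and put $M=S(W)\otimes M_0$. By Lemma \ref{split} and Shapiro's lemma, it is enough to show that $\mathcal M=H_1(J,S(W)\otimes M)$ vanishes.

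Let $L=\Q_pv$. The group $J$ is transitive on $v^\perp\setminus L$ with unipotent stabilizers, and these have no higher homology. The $J$-space $W\setminus v^\perp$ is $\Q_p^\times\times J/\SL_2$. As an $\SL_2$-module, $M$ has a tensor factor $S(\Q_p^2)$, so $H_1(\SL_2,M)=0$ by Lemma \ref{split} again. Thus restriction to $L$ gives an injection
\[
\mathcal M\longrightarrow S(L)\otimes H_1(J,M).
\]
Multiplication by a character of $W/v^\perp$ commutes with $J$ and is trivial on $S(L)$, so it is trivial on $\mathcal M$. Conjugating by $\mathfrak F$, we find that the translations along $L$ are trivial on $\mathcal M$. But they have no nonzero invariants in $S(L)\otimes H_1(J,M)$.
\end{proof}

\subsection{Principal special divisors}

We identify a special divisor with complex coefficients with a function $f$ on the positive lines $\ell\subset V$ that is invariant under a congruence subgroup and supported on finitely many orbits. We call $f$ \emph{principal} if it is a linear combination of special divisors of meromorphic modular forms, of any weights.

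Let $r$ be a linear form on genus one cochains that is fixed by a congruence subgroup and involves finitely many coefficients. For $\varphi\in S(V)$ put
\[
\dv(r,\varphi)(\ell)=r\Big(h\mapsto\sum_{0\ne x\in\ell}(\rho(h)^{-1}\varphi)(x)\,q^{Q(x)}\Big).
\]
By \eqref{orbits}, these divisors span all special divisors. Suppose that $r=r_F$ is a relation. Then $\dv(r,\varphi)$ is, up to a scalar, the divisor of the Borcherds lift of the vector valued form $\sum_h(F|h)\rho(h)^{-1}\varphi$. It is therefore principal, by \cite[Theorem 13.3]{Bo1} and the rationality theorem of \cite{McG}.

\begin{proposition}\label{converse}
Every principal special divisor is a sum of divisors $\dv(r,\varphi)$ in which $r$ is a relation.
\end{proposition}

For lattices that split a hyperbolic plane over $\Z$ this is due to Bruinier \cite{Br1}, \cite{Br2}. We follow his method, and use Lemma \ref{split} to remove the condition on the level.

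\begin{proof}
The map $\dv$ factors through the $G_1$-coinvariants. The linear forms $r$ modulo relations form the smooth dual of the space $\mathrm{Cusp}_k$ of cusp forms, which the Petersson product identifies with $\overline{\mathrm{Cusp}}_k$. So a presentation of a special divisor gives a class
\[
\eta=\sum_i\bar g_i\otimes\varphi_i\in\big(\overline{\mathrm{Cusp}}_k\otimes S(V)\big)_{G_1}.
\]
It suffices to show that $\eta=0$ if the divisor is principal. In that case the Kudla--Millson lift of $\eta$, a harmonic $(1,1)$-form, vanishes; see \cite[Theorem 4.23 and Chapter 5]{Br1} and \cite{BF}. We show that the lift is injective on the coinvariants. By strong approximation its kernel is stable under $\Spin(V)(\Af)$.

Write $V$ as the sum of a rational hyperbolic plane and a space $V_0$, so that $S(V_p)=S(\Q_p^2)\otimes S(V_{0,p})$. Let $\eta$ be in the kernel, and let $\Sigma$ be a finite set of primes outside which all data are unramified. The dilation by $p^2$ comes from $\Spin(V_p)$. So does the product of $\mathfrak F$ with a suitable reflection of $V_{0,p}$. By Lemma \ref{split} we may therefore assume that the components at all $p\in\Sigma$ lie in $S(\Q_p^2\setminus0)\otimes S(V_{0,p})$.

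The product of these modules is compactly induced from the upper unipotent group $U_\Sigma$. So we may take the $\Sigma$-component of $\varphi_i$ to be $1_O\otimes1_{B_i}$, where $O$ is a small neighborhood of the standard $U_\Sigma$-fixed vector and the $B_i\subset V_0(\Q_\Sigma)$ are disjoint compact open sets.

Let $y\in V_0\cap B_i$ be primitive outside $\Sigma$, with $Q(y)>0$. The $y$-th Fourier coefficient of the lift is computed by unfolding in \cite[Theorem 5.9]{Br1}. With our choices only one term survives, and the coefficient is a nonzero multiple of the conjugate of the $Q(y)$-th coefficient of $g_i$. By strong approximation, $g_i$ thus has no exponent in the compact open set $Q(B_i)\subset\Q_\Sigma$. Hence $\bar g_i\otimes1_{B_i}$ vanishes in the $U_\Sigma$-coinvariants, and $\eta=0$.
\end{proof}

In particular, a modular function with special divisor has a power that is a constant multiple of a Borcherds product.

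\subsection{Syzygies}

A \emph{flag} is a pair $(\ell,U)$ consisting of a positive plane $U\subset V$ and a line $\ell\subset U$. For fixed $\ell$, the planes $U$ correspond to the positive lines of $\ell^\perp$, that is, to the special divisors of $\DD_\ell$.

\begin{definition}
A \emph{syzygy} for $\Lambda$ is a $\Lambda$-invariant function $\sigma$ on flags, supported on finitely many orbits, such that each $\sigma(\ell,\cdot)$ is a principal divisor on $\DD_\ell$ and $\sum_{\ell\subset U}\sigma(\ell,U)=0$ for each $U$.
\end{definition}

For special divisors $f,g$ put
\[
\partial(f,g)(\ell,U)=\sum_{\ell'\subset U}\big(f(\ell')g(\ell)-f(\ell)g(\ell')\big).
\]
If $f=\dv\Psi_1$ and $g=\dv\Psi_2$, this is the order along $\DD_U$ of the tame symbol $\pm(\Psi_1^{g(\ell)}/\Psi_2^{f(\ell)})|_{\DD_\ell}$. If $f$ and $g$ are invariant under $\Lambda'\subset\Lambda$, we write $\Tr\partial(f,g)$ for the sum of the translates over $\Lambda'\bs\Lambda$.

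\begin{theorem}\label{syz}
Let $d\ge7$. Every syzygy for $\Lambda$ is a linear combination of the functions $\Tr\partial(f,g)$ with $f$ and $g$ principal.
\end{theorem}

\begin{proof}
We pair functions on flags by summing over $\Lambda$-orbits. Let $\lambda$ be any $\Lambda$-invariant function on flags that pairs to zero with all $\Tr\partial(f,g)$. We must show that it pairs to zero with every syzygy. For $\varphi\in S(V^2)^\Lambda$ put
\[
c^\lambda_\varphi(g)=\sum_{\substack{x=(x_1,x_2)\in\Lambda\bs V^2\\Q(x)>0}}(\rho(g)^{-1}\varphi)(x)\;\lambda(\Q x_2,\Q x_1+\Q x_2)\;\e(\tr Q(x)Z).
\]
This defines a $G$-equivariant map $S(V^2)^\Lambda\to\cC_k$.

The space $S(V^2)^\Lambda$ is spanned by the traces $\varphi$ of products $\varphi_1\otimes\varphi_2$. Since $\Lambda$ is neat, the stabilizer of a positive plane fixes it pointwise. Unwinding the definitions therefore gives
\[
(r_1\otimes r_2)(\res_1c^\lambda_\varphi)=\big\langle\lambda,\ \Tr\partial(\dv(r_1,\varphi_1),\dv(r_2,\varphi_2))\big\rangle=0
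\]
for all relations $r_1,r_2$. By equivariance the class of $c^\lambda_\varphi$ lies in $\cK_k$. Theorem C shows that $c^\lambda_\varphi=s_\varphi+j_\varphi$ with $s_\varphi\in\cS_k$ and $j_\varphi\in\cJ_k$. Since $\cS_k\cap\cJ_k$ is admissible, Lemma \ref{flat} allows us to choose $s_\varphi$ linear and equivariant in $\varphi$.

By equivariance under translations, the $T$-th coefficient of $s_\varphi(1)$ depends only on the restriction of $\varphi$ to the adelic quadric $Q(x)=T$. By \eqref{orbits} it equals $\sum s(x)\varphi(x)$, summed over the $\Lambda$-orbits of rational $x$ with $Q(x)=T$, for some function $s$. Equivariance under $P$ shows that $s(x)$ depends only on the plane spanned by $x$. Put $\lambda'(\ell,U)=\lambda(\ell,U)-s(U)$. Then $c^{\lambda'}_\varphi\in\cJ_k$ for all $\varphi$. The function $s$ pairs to zero with every syzygy, so it remains to treat $\lambda'$.

Fix a positive line $\ell=\Q x_0$, with stabilizer $\Lambda_\ell$. Let $\varphi_1=\varphi'\otimes\varphi''$, where $\varphi'\in S(\ell^\perp)$ and $0\neq\varphi''\in S(\ell)$. Let $\Lambda'\subset\Lambda$ fix $\varphi_1$. By \eqref{orbits} there is a $\Lambda'$-invariant $\varphi_2\in S(V)$ that agrees with the characteristic function of $\Lambda'x_0$ on the vectors of norm $Q(x_0)$. Let $\varphi$ be the trace of $\varphi_1\otimes\varphi_2$. The coefficient of $q_2^{Q(x_0)}$ in $c^{\lambda'}_\varphi((h,1))$ is the product of $\theta_{\varphi''}|h$, where $\theta_{\varphi''}$ is the Jacobi theta series of $\varphi''$, with
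\[
a(h)=\sum_{\substack{y\in\Lambda_\ell\bs\ell^\perp\\Q(y)>0}}\ \sum_{\gamma\in\Lambda'_\ell\bs\Lambda_\ell}(\rho(h)^{-1}\varphi')(\gamma y)\;\lambda'(\ell,\ell+\Q y)\;q^{Q(y)}.
\]
The product is a Jacobi form, so $a$ is a cusp form of weight $k-1/2$. Hence $\lambda'(\ell,\cdot)$ pairs to zero with the trace of $\dv(r,\varphi')$ for every relation $r$. By Proposition \ref{converse} for $\ell^\perp$, it pairs to zero with every $\Lambda_\ell$-invariant principal divisor on $\DD_\ell$. So $\lambda'$ pairs to zero with every syzygy.
\end{proof}

\section{Higher Chow cycles and Beilinson's conjecture}

We return to $X=\Lambda\bs\DD$ with $d\ge7$. The statements below are compatible with pull-back and norm along finite \'etale coverings, so we may assume that $\Lambda$ is as in Section 4. Consider the Gersten complex
\[
K_2(\C(X))_\Q\stackrel{\partial}{\longrightarrow}\bigoplus_D\C(D)^\times_\Q\stackrel{\dv}{\longrightarrow}\mathrm Z^2(X)_\Q .
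\]
Its middle cohomology is $\CH^2(X,1)_\Q$. For $Y\subset X$ open, $H^2_{\mathcal M}(Y,\Q(2))$ consists of the elements of $K_2(\C(X))_\Q$ without tame symbols on $Y$. The normalization of a special divisor is $\Lambda_\ell\bs\DD_\ell$. By the Koecher principle, a meromorphic modular form on it is determined by its divisor up to a constant, and so is its weight.

\subsection{Special cycles in $\CH^2(X,1)$}

The following theorem implies Theorem B.

\begin{theorem}\label{decomp}
Let $\xi=\sum_i(D_i,u_i)$ be as in Theorem B, where we allow $u_i\in\C(D_i)^\times_\Q$. There is a rational linear combination $\beta$ of Borcherds symbols such that $\xi-\partial\beta=\sum_D(D,c_D)$, with $D$ special and $c_D\in\C^\times\otimes\Q$.
\end{theorem}

\begin{proof}
The orders of the functions $u_i$, pulled back to the domains $\DD_\ell$, define a rational valued syzygy $\sigma$. By Theorem \ref{syz} it is a rational linear combination of functions $\Tr\partial(f,g)$, where $f$ and $g$ are divisors of Borcherds products.

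We reduce to products of weight zero. If a nonzero weight occurs, taking a norm gives a $\Lambda$-invariant principal rational divisor $f_0$ of weight one. Subtracting multiples of $f_0$ from each $f$ and $g$, we get $\sigma=\sigma'+\partial(f_0,h)$. Here $\sigma'$ is built from divisors of weight zero, and $h$ is a $\Lambda$-invariant principal divisor of weight zero. On $\DD_\ell$, the divisor $\partial(f_0,h)(\ell,\cdot)$ has weight $h(\ell)$, whereas $\sigma(\ell,\cdot)$ and $\sigma'(\ell,\cdot)$ have weight zero. Hence $h=0$.

The pull-back of $\mathrm N_{X'/X}\{\Psi_1,\Psi_2\}$ to a Galois covering is the sum of the translates of $\{\Psi_1,\Psi_2\}$ over $\Lambda'\bs\Lambda$. So we obtain a combination $\beta$ of Borcherds symbols such that $\xi$ and $\partial\beta$ have the same divisor on the normalization of each $D$. Their quotient is constant there.
\end{proof}

\subsection{Logarithmic two-forms}

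\begin{proof}[Proof of Theorem A]
We use two facts about $X$. First, $H^1(X,\Q)=0$ by Kazhdan's property (T), so $\Pic(X)_\Q$ injects into $H^2(X,\Q(1))$. Second, the boundary of the Baily--Borel compactification has codimension $d-1>2$. So $H^2(X,\Q)$ agrees with intersection cohomology and is pure of weight $2$.

For a smooth variety $Y'$, Deligne--Beilinson cohomology sits in an exact sequence
\begin{equation}\label{deligne}
0\to H^1(Y',\C/\Q(2))\to H^2_{\mathcal D}(Y',\Q(2))\to H^2(Y',\Q(2))\cap F^2\to0,
\end{equation}
and $H^1_{\mathcal D}(Y',\Q(1))=\mathcal O(Y')^\times_\Q$.

Let $\alpha\in H^2(Y,\Q(2))\cap F^2$, and lift it to $\tilde\alpha\in H^2_{\mathcal D}(Y,\Q(2))$. Its residue along a component $D$ of $X\setminus Y$ is a unit $u_D$ away from the singular locus of $X\setminus Y$. That locus is a union of special subvarieties of codimension two. The composite of two successive residue maps is zero, so $\sum_D\dv(u_D)=0$. We apply Theorem \ref{decomp} to $\xi=\sum_D(D,u_D)$, and obtain $\beta$ and constants $c_D$.

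Let $Y'\subset Y$ be the complement of a special divisor that contains the support of $\partial\beta$. The class
\[
\delta=\tilde\alpha-\mathrm{reg}(\beta)\in H^2_{\mathcal D}(Y',\Q(2))
\]
has the constant residues $c_D$. Its image in $H^2(Y',\Q(2))$ therefore has no residues, and comes from $H^2(X,\Q(2))$. A rational class of weight $2$ in $F^2$ is zero. So $\alpha=\dlog\beta$ on $Y'$, and by \eqref{deligne} the class $\delta$ lies in $H^1(Y',\C/\Q(2))$.

The Gysin sequence now gives $\sum_Dc_D\otimes[D]=0$ in $\C^\times\otimes H^2(X,\Q(1))$, and hence in $\C^\times\otimes\Pic(X)_\Q$. Thus
\[
\sum_Dc_D\otimes D=\sum_ic_i\otimes\dv(\Psi_i),
\]
where $c_i\in\C^\times\otimes\Q$ and the $\Psi_i$ are rational functions with special divisors. By Proposition \ref{converse} we may take the $\Psi_i$ to be Borcherds products. Put $\beta'=\beta+\sum_i\{c_i,\Psi_i\}$. Then $\partial\beta'=\xi$ is supported outside $Y$, so $\beta'\in H^2_{\mathcal M}(Y,\Q(2))$. The logarithmic forms $\dlog\beta'$ and $\alpha$ agree on $Y'$, and therefore on $Y$.
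\end{proof}

\begin{thebibliography}{BBK}

\bibitem[APS]{APS} J.~Adams, D.~Prasad, G.~Savin, \emph{Euler--Poincar\'e characteristic for the oscillator representation}, in: Representation theory, number theory, and invariant theory, Progr. Math. 323 (2017).

\bibitem[AK]{AK} D.~Arapura, M.~Kumar, \emph{Beilinson--Hodge cycles on semiabelian varieties}, Math. Res. Lett. 16 (2009).

\bibitem[AS]{AS} M.~Asakura, S.~Saito, \emph{Noether--Lefschetz locus for Beilinson--Hodge cycles I}, Math. Z. 252 (2006).

\bibitem[BT]{BT} H.~Bass, J.~Tate, \emph{The Milnor ring of a global field}, in: Lecture Notes in Math. 342, Springer (1973).

\bibitem[Be]{Be} A.~Beilinson, \emph{Notes on absolute Hodge cohomology}, Contemp. Math. 55 (1986).

\bibitem[Bo1]{Bo1} R.~E.~Borcherds, \emph{Automorphic forms with singularities on Grassmannians}, Invent. Math. 132 (1998).

\bibitem[Bo2]{Bo2} R.~E.~Borcherds, \emph{The Gross--Kohnen--Zagier theorem in higher dimensions}, Duke Math. J. 97 (1999).

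\bibitem[Bri]{Bri} E.~Brieskorn, \emph{Sur les groupes de tresses}, in: Lecture Notes in Math. 317, Springer (1973).

\bibitem[Br1]{Br1} J.~H.~Bruinier, \emph{Borcherds products on $\mathrm O(2,l)$ and Chern classes of Heegner divisors}, Lecture Notes in Math. 1780, Springer (2002).

\bibitem[Br2]{Br2} J.~H.~Bruinier, \emph{On the converse theorem for Borcherds products}, J. Algebra 397 (2014).

\bibitem[Br3]{Br3} J.~H.~Bruinier, \emph{Vector valued formal Fourier--Jacobi series}, Proc. Amer. Math. Soc. 143 (2015).

\bibitem[BBK]{BBK} J.~H.~Bruinier, J.~I.~Burgos Gil, U.~K\"uhn, \emph{Borcherds products and arithmetic intersection theory on Hilbert modular surfaces}, Duke Math. J. 139 (2007).

\bibitem[BF]{BF} J.~H.~Bruinier, J.~Funke, \emph{On two geometric theta lifts}, Duke Math. J. 125 (2004).

\bibitem[BR]{BR} J.~H.~Bruinier, M.~Raum, \emph{Formal Siegel modular forms for arithmetic subgroups}, arXiv:2402.06572.

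\bibitem[Ch]{Ch} A.~Chatzistamatiou, \emph{On the Beilinson--Hodge conjecture for $H^2$ and rational varieties}, arXiv:1104.4976.

\bibitem[dJL]{dJL} R.~de Jeu, J.~D.~Lewis, \emph{Beilinson's Hodge conjecture for smooth varieties}, arXiv:1104.4364.

\bibitem[FC]{FC} G.~Faltings, C.-L.~Chai, \emph{Degeneration of abelian varieties}, Springer (1990).

\bibitem[Fa]{Fa} H.~Fan, \emph{On the cohomological dimension of Siegel modular varieties and the modularity of formal Siegel modular forms}, arXiv:2511.00799.

\bibitem[Fl]{Fl} M.~Flores, \emph{Modularity of formal Fourier--Jacobi series from a cohomological point of view}, arXiv:2411.12691.

\bibitem[GSZ]{GSZ} V.~Gritsenko, N.-P.~Skoruppa, D.~Zagier, \emph{Theta blocks}, arXiv:1907.00188.

\bibitem[Ig]{Ig} J.~Igusa, \emph{A desingularization problem in the theory of Siegel modular functions}, Math. Ann. 168 (1967).

\bibitem[Ma]{Ma} S.~Ma, \emph{Borcherds products approximating Gersten complex}, arXiv:2601.13643.

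\bibitem[McG]{McG} W.~J.~McGraw, \emph{The rationality of vector valued modular forms associated with the Weil representation}, Math. Ann. 326 (2003).

\bibitem[Mi]{Mi} S.~Mildenhall, \emph{Cycles in a product of elliptic curves, and a group analogous to the class group}, Duke Math. J. 67 (1992).

\bibitem[Ra]{Ra} M.~Westerholt-Raum, \emph{Formal Fourier Jacobi expansions and special cycles of codimension two}, Compos. Math. 151 (2015).

\bibitem[Su]{Su} J.~Su, \emph{Coherent cohomology of Shimura varieties and automorphic forms}, arXiv:1810.12056.

\bibitem[Ve]{Ve} T.~N.~Venkataramana, \emph{Cohomology of compact locally symmetric spaces}, Compos. Math. 125 (2001).

\bibitem[Zh]{Zh} W.~Zhang, \emph{Modularity of generating functions of special cycles on Shimura varieties}, thesis, Columbia University (2009).

\end{thebibliography}

\end{document}
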